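\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\DeclareMathOperator\End{End}
\DeclareMathOperator\Hom{Hom}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand\e{\varepsilon}
\newcommand\p{\partial}
\newcommand\ox{\otimes}
\newcommand\one{{\mathbf 1}}
\newcommand\dC{{\mathbf C}}
\newcommand\cA{{\cal A}}
\newcommand\cC{{\cal C}}
\newcommand\cH{{\cal H}}
\newcommand\cK{{\cal K}}
\newcommand\cT{{\cal T}}
\newcommand\cY{{\cal Y}}

\begin{document}

\title{Construction of Dual Bases from a Braiding:\\
Flatness of Coquasitriangular Hopf Algebras\\
and Rigidity of Vertex Tensor Categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

{\small {\bf Abstract.} A form of Cramer's rule is derived which needs a
braiding but no determinant. It shows that a coquasitriangular Hopf algebra
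over any field is projective and faithfully flat over each of its Hopf
subalgebras. It also shows that, in an abelian braided category with right
exact tensor product and simple unit, a nondegenerate pairing of less than
factorial growth is a duality. Hence the modules of a simple,
self-contragredient, $C_2$-cofinite vertex operator algebra of CFT type form
a rigid category, as conjectured by Huang. Semisimplicity is not assumed in
either case.

}

\section{Introduction}

Two long-standing problems ask for dual bases of modules. One is whether a
Hopf algebra is faithfully flat over its Hopf subalgebras
(cf.~\cite{Mon} Question 3.5.4). The answer is positive for commutative Hopf
algebras and negative in general. For coquasitriangular ones it has, as far
as we know, remained undecided. The other is the conjecture that the modules
of a simple, self-contragredient, $C_2$-cofinite vertex operator algebra form
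a rigid category (cf.~\cite{Hu3,GR}). We solve both affirmatively.

Our method is related to Hermisson's construction of differential calculi on
quantum homogeneous spaces (cf.~\cite{He}). He turns a free module into a
bimodule by means of the universal $r$-form, and obtains the coefficient
functionals of a basis, the partial derivatives, in two steps. First the
commutation rule of the $r$-form shows that a certain multiple of them takes
values in the required algebra. Then the multiplier, a matrix which is
assumed to be invertible, is cancelled. We use the bimodule for the first
problem, and our proofs have two analogous steps. Our multiplier comes from a relation between braids, which exists
by a count of the kind used by Etingof and Penneys (cf.~\cite{EP}), and it
can be cancelled because the algebra is simple.

Section \ref{genfacts} fixes the notation, provides the relation and
describes the two problems as examples, together with what was known about
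them. In Section \ref{mainres} dual bases are constructed, with elements in
Theorem \ref{local} and without them in Theorem \ref{dual}. The two problems
are settled in Theorems \ref{hopf} and \ref{voa}.

\section{Definitions and general facts}
\label{genfacts}

The ground field is arbitrary, except that vertex operator algebras are
complex. Monoidal categories are linear, have a bilinear tensor product and
are treated as strict. We write $\one$ for the unit object, $1$ or $1_X$ for
identity morphisms, $X^n$ for tensor powers and
$c_{X,Y}:X\ox Y\to Y\ox X$ for a braiding. Let $B_n(X)$ be the unital
subalgebra of $\End(X^n)$ generated by the morphisms $1\ox c_{X,X}\ox 1$. It
contains
\begin{displaymath}
s_i = 1_{X^{i-1}}\ox c_{X,X^{n-i}}, \qquad i = 1,\,\dots,\,n,
\end{displaymath}
which carries the $i$-th factor to the last place.

\begin{lemma}
\label{relation}
For each $n\geq0$ let $\lambda_n$ be a linear map defined on $B_n(X)$.
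Suppose that $\lambda_0\neq0$ and that some $\lambda_m$ has rank less than
$m!$. Then there are $n\geq1$ and $b_1,\,\dots,\,b_n\in B_{n-1}(X)$, not all
in the kernel of $\lambda_{n-1}$, such that
\begin{displaymath}
\lambda_n\Bigl(\,\sum_{i=1}^n\,(b_i\ox 1_X)\,s_i\Bigr) = 0.
\end{displaymath}
\end{lemma}

\begin{proof}
Take the least $n$ for which $\lambda_n$ has rank less than $n!$. Then
$n\geq1$, and $\lambda_{n-1}$ is injective on a subspace $U$ of dimension
$(n-1)!$. The displayed expression is a linear function of
$(b_1,\,\dots,\,b_n)\in U^{\oplus n}$. This space has dimension $n!$, so the
function has a nonzero kernel.
\end{proof}

The model is a vector space of dimension $n-1$ with the flip as braiding.
There the antisymmetrizer of $n$ factors vanishes, and its expansion along
the last factor is Cramer's rule.

A \emph{pairing} is a morphism $e:X\ox Y\to\one$. We call it
\emph{nondegenerate} if, for all $f:Z\to X$ and $g:Z\to Y$, the equation
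$e\,(f\ox1_Y)=0$ implies $f=0$ and $e\,(1_X\ox g)=0$ implies $g=0$. It is a
\emph{duality} if there is $\eta:\one\to Y\ox X$ with
\begin{equation}
\label{zigzag}
(e\ox1_X)\,(1_X\ox\eta) = 1_X, \qquad (1_Y\ox e)\,(\eta\ox1_Y) = 1_Y.
\end{equation}
In a braided category $Y$ is then a dual of $X$ on both sides, and $X$ is
called rigid. We define nested pairings $e_n:X^n\ox Y^n\to\one$ by $e_0=1$
and $e_n = e_{n-1}\,(1_{X^{n-1}}\ox e\ox1_{Y^{n-1}})$, so that
\begin{equation}
\label{nest}
e_{j+l} = e_j\,(1_{X^j}\ox e_l\ox1_{Y^j}).
\end{equation}
The naturality of $c_{X\ox Y,W}$ and $c_{W,X\ox Y}$ with respect to $e$ gives
two identities between morphisms $X\ox W\ox Y\to W$:
\begin{eqnarray}
\label{slide}
(1_W\ox e)\,(c_{X,W}\ox1_Y) &=& (e\ox1_W)\,(1_X\ox c_{Y,W}^{-1}), \\[1ex]
\label{slideb}
(e\ox1_W)\,(1_X\ox c_{W,Y}) &=& (1_W\ox e)\,(c_{W,X}^{-1}\ox1_Y).
\end{eqnarray}

\begin{lemma}
\label{transpose}
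For every $b\in B_n(X)$ there is $b'\in B_n(Y)$ with
$e_n\,(b\ox1) = e_n\,(1\ox b')$.
\end{lemma}

\begin{proof}
The elements $b$ with this property form a subalgebra, so by \eqref{nest} it
is enough to treat $n=2$, $b=c_{X,X}$. By \eqref{slide} with $W=X$ and
\eqref{slideb} with $W=Y$, both $e_2\,(c_{X,X}\ox1)$ and
$e_2\,(1\ox c_{Y,Y})$ are equal to
$(e\ox e)\,(1_X\ox c_{Y,X}^{-1}\ox1_Y)$.
\end{proof}

Now let $\cH$ be a coquasitriangular Hopf algebra. Its universal $r$-form
$r$ has a convolution inverse $\bar r$ and satisfies, in Sweedler's notation,
\begin{equation}
\label{cqcc}
a\,b = \bar r(a_{(1)}\ox b_{(1)})\;b_{(2)}\,a_{(2)}\;r(a_{(3)}\ox b_{(3)}).
\end{equation}
The right $\cH$-comodules form a braided category with
$c(x\ox y) = y_{(0)}\ox x_{(0)}\,r(x_{(1)}\ox y_{(1)})$. The square of the
antipode $S$ is conjugation by a convolution invertible functional. So $S$ is
bijective, and $S^2$ preserves every subcoalgebra (cf.~\cite{KS} Ch.~10).

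A comodule algebra $\cA$ with multiplication $\mu$ is \emph{braided
commutative} if $\mu\,c_{\cA,\cA}=\mu$. It is \emph{simple} if $0$ and $\cA$
are its only ideals which are subcomodules. A \emph{local module} over a
braided commutative $\cA$ is an $\cA$-bimodule $M$ in the category of
comodules whose left and right operations satisfy
$\mu_l = \mu_r\,c_{\cA,M}$ and $\mu_r = \mu_l\,c_{M,\cA}$
(cf.~\cite{Pa}). Equivalently, $\cA\oplus M$ with $M\,M=0$ is a braided
commutative algebra. A subcomodule which is a submodule on one side is again
a local module, and so is the quotient by it.

\subsubsection*{Example 1: Hopf subalgebras}

The $\cH$-bicomodules are the right comodules of the Hopf algebra
$\cH^{\rm cop}\ox\cH$. This is coquasitriangular, with $\bar r$ on the first
factor and $r$ on the second, and the braiding reads
\begin{displaymath}
c(x\ox y) = \bar r(x_{(-1)}\ox y_{(-1)})\;y_{(0)}\ox x_{(0)}\;
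r(x_{(1)}\ox y_{(1)}).
\end{displaymath}
Equation \eqref{cqcc} thus expresses the well-known fact that $\cH$ is
braided commutative as a bicomodule algebra. The same holds for every Hopf
subalgebra $\cK$, and $\cH$ is a local $\cK$-module.

Faithful flatness of a Hopf algebra over its Hopf subalgebras is known if it
is commutative or cocommutative \cite{Ta1}, pointed \cite{Ra},
finite-dimensional \cite{NZ} or cosemisimple \cite{Ch}. It is also known
under noetherian or polynomial identity hypotheses combined with residual
finite-dimensionality \cite{Sk2,Sk3}. The first counterexamples are due to
Schauenburg \cite{Scha}; see \cite{Sk4} for a recent account of the subject.
None of these finiteness or coradical conditions will be imposed here.

\subsubsection*{Example 2: Vertex operator algebras}

Let $V$ be a simple vertex operator algebra which is isomorphic to its
contragredient $V'$ and of CFT type, i.~e. $V_n=0$ for $n<0$ and
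$\dim V_0=1$. By a module we mean a grading-restricted generalized module.
Let $\cC$ be a full category of modules which contains $V$, is closed under
finite sums, subquotients and contragredients, and carries the braided
monoidal structure of Huang, Lepowsky and Zhang \cite{HLZ}. Its unit is $V$,
its tensor product $\boxtimes$ is right exact, and the symmetries of
intertwining operators give isomorphisms
\begin{equation}
\label{gv}
\Hom(W_1\boxtimes W_2,\,V) \cong \Hom(W_1,\,W_2'),
\end{equation}
natural in both variables (cf.~\cite{HLZ,ALSW}). Let
$e_W:W\boxtimes W'\to V$ correspond to the identification $W=W''$. Under
\eqref{gv} the morphism $e_W\,(f\boxtimes1)$ corresponds to $f$, and
$e_W\,(1\boxtimes g)$ to the transpose of $g$. Hence $e_W$ is nondegenerate.

If $V$ is $C_2$-cofinite, the category of all modules is such a category
$\cC$. Moreover its objects have finite length, and it has only finitely many
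simple objects up to isomorphism (cf.~\cite{Hu2}). The rigidity conjecture
asserts that in this case every module is rigid. Huang proved this for
semisimple $\cC$ by way of the Verlinde formula \cite{Hu1}. Beyond that it
was known for particular algebras such as the triplet algebras \cite{TW},
under a hypothesis on the modular transform of the character of $V$
\cite{Mc}, and for certain extensions and subalgebras of algebras for which
it holds \cite{CMSY}. Closest to our approach is the theorem of Etingof and
Penneys that non-negligible objects of moderate growth in a braided category
are rigid \cite{EP}. It requires $\one$ to be a direct summand of $X\ox Y$.
This recovers the semisimple case, but it cannot apply to a projective module
of a nonsemisimple $\cC$.

\section{Construction}
\label{mainres}

\begin{theorem}
\label{local}
Let $\cA$ be a simple, braided commutative comodule algebra over a
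coquasitriangular Hopf algebra. Then every local module $M$ is projective as
a left $\cA$-module.
\end{theorem}

\begin{proof}
Every comodule is the sum of its finite-dimensional subcomodules. So $M$ is
the union of a continuous well-ordered chain of local submodules, starting at
$0$, in which each successive quotient is generated by a finite-dimensional
subcomodule. If these quotients are projective, $M$ is isomorphic to their
direct sum. We may therefore assume that $M=\iota(X)\,\cA$, where $X$ is a
finite-dimensional comodule and $\iota:X\to M$ is colinear.

\emph{The bimodule.} Put $\cA'=\cA\oplus M$. Let $\cT = T(X)\ox\cA'$ be the
braided tensor product of the tensor algebra of $X$ with $\cA'$. It is a
comodule algebra containing both factors, and $a\,t = c(a\ox t)$ for
$a\in\cA'$, $t\in T(X)$. We use three of its properties.
\begin{enumerate}
\item[(a)] On $\cA'\ox\cT$ the multiplication satisfies
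$\mu=\mu\,c_{\cA',\cT}$, because $\cA'$ is braided commutative. In particular
$\cA\,N=N\cA$ and $M\,N=N\,M$ for every subcomodule $N$ of $\cT$.
\item[(b)] The multiplication maps $\cA\ox X^l$ bijectively onto
$X^l\ox\cA$, and $M\ox X^l$ bijectively onto $X^l\ox M$.
\item[(c)] If $b$ is a colinear endomorphism of $X^l$, then $b\ox1$ commutes
on $X^l\ox\cA'$ with left and right multiplication by $\cA'$, by naturality
of $c$. We denote it by $b$ as well.
\end{enumerate}
The subspace $\Gamma=X\ox\cA$ is an $\cA$-bimodule. Its power
$\Gamma^l = X^l\ox\cA$ in $\cT$ is also its $l$-th tensor power over $\cA$.
The surjection $p:\Gamma\to M:x\ox a\mapsto\iota(x)\,a$ is colinear and right
$\cA$-linear, hence left $\cA$-linear by (a). Let $R$ be its kernel.

Since $\dim B_m(X)\leq(\dim X)^{2m}$, Lemma \ref{relation} applies with the
identity maps as $\lambda_n$. It gives $b_1,\,\dots,\,b_n\in B_{n-1}(X)$, not
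all zero, with $\sum_i(b_i\ox1)\,s_i=0$. We define bimodule maps
\begin{displaymath}
\p_i:\Gamma^n\to X^{n-1}\ox M:
\gamma_1\cdots\gamma_n\mapsto
\gamma_1\cdots\gamma_{i-1}\,p(\gamma_i)\,\gamma_{i+1}\cdots\gamma_n.
\end{displaymath}
On $X^n$, which generates $\Gamma^n$ as a right module, $\p_i$ equals
$(1\ox\iota)\,s_i$. Therefore
\begin{equation}
\label{cramer}
b_1\,\p_1+\cdots+b_n\,\p_n = 0.
\end{equation}

\emph{The multiplier.} For $I\subset\{1,\,\dots,\,n\}$ put $N_l=R$ if
$l\in I$ and $N_l=\Gamma$ otherwise. For $i\notin I$ put
\begin{displaymath}
P(I,i) = N_1\cdots N_{i-1}\,N_{i+1}\cdots N_n\subset\Gamma^{n-1},
\end{displaymath}
an empty product being $\cA$. The space $\p_i(N_1\cdots N_n)$ is zero for
$i\in I$, and by (a) it is contained in $P(I,i)\,M$ for $i\notin I$. Choose
$I$ of largest cardinality such that $b_j(P(I,j))\neq0$ for some $j\notin I$;
the empty set has this property. For this $I$ choose the least such $j$.

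Put $L=N_1\cdots N_{j-1}$. Fix $y\in L$ and $z=z_{j+1}\cdots z_n$ with
$z_l\in N_l$. For $i>j$, $i\notin I$, property (a) allows us to write
\begin{displaymath}
z_{j+1}\cdots p(z_i)\cdots z_n = \sum_k z_{ik}\,x_{ik}
\end{displaymath}
as a finite sum with $z_{ik}\in N_{j+1}\cdots N_{i-1}\,N_{i+1}\cdots N_n$ and
$x_{ik}\in M$. We apply \eqref{cramer} to $y'\gamma\,z$, where $y'\in L$ and
$\gamma\in\Gamma$ are arbitrary. The terms with $i\in I$ vanish, and so do
those with $i<j$ by the choice of $j$. There remains
\begin{equation}
\label{expand}
b_j(y'\,p(\gamma)\,z) = -\sum_{i,k}\,b_i(y'\gamma\,z_{ik})\;x_{ik}.
\end{equation}
If $\gamma\in R$, then $y'\gamma\,z_{ik}$ lies in $P(I\cup\{j\},i)$, which
$b_i$ annihilates by the choice of $I$. Since $L\ox_\cA M$ is the quotient of
$L\ox_\cA\Gamma$ by the image of $L\ox_\cA R$, there are left $\cA$-linear
maps
\begin{displaymath}
\psi_{ik}:L\ox_\cA M\to\Gamma^{n-1}:
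y'\ox p(\gamma)\mapsto b_i(y'\gamma\,z_{ik}).
\end{displaymath}

For $m\in M$ let $\theta(m)$ be the class of $c_{M,L}(m\ox y)$ in
$L\ox_\cA M$. By (a), the multiplication of $\cT$ sends $\theta(m)$ to
$m\,y$. The map $\theta$ is left $\cA$-linear. Indeed, we have
\begin{displaymath}
c_{M,L}(a\,m\ox y) =
(1\ox\mu)\,(c_{\cA,L}\ox1)\bigl(a\ox c_{M,L}(m\ox y)\bigr),
\end{displaymath}
and in $L\ox_\cA M$ we may replace $(1\ox\mu)\,(c_{\cA,L}\ox1)$ by
$\mu\,c_{\cA,L}\ox1=\mu\ox1$. With $w=b_j(y\,z)\in\Gamma^{n-1}$, equation
\eqref{expand} and (c) now give
\begin{equation}
\label{multiple}
m\,w = b_j(m\,y\,z) = -\sum_{i,k}\,\psi_{ik}(\theta(m))\;x_{ik}
\qquad\mbox{ for all $m\in M$.}
\end{equation}

\emph{Cancellation.} Let $J$ be the set of those $a\in\cA$ for which there
are finitely many left $\cA$-linear maps $\varphi_t:M\to\cA$ and elements
$x_t\in M$ with $m\,a=\sum_t\varphi_t(m)\,x_t$ for all $m$. It is a right
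ideal. Take a basis $(f_\alpha)$ of $X^{n-1}$ and write, using (b),
\begin{displaymath}
w=\sum_\beta w_\beta\,f_\beta,\qquad
\psi_{ik}(\theta(m))=\sum_\alpha\varphi_{ik\alpha}(m)\,f_\alpha,\qquad
f_\alpha\,x_{ik}=\sum_\beta x_{ik\alpha\beta}\,f_\beta
\end{displaymath}
with $w_\beta,\,\varphi_{ik\alpha}(m)\in\cA$ and $x_{ik\alpha\beta}\in M$.
The $\varphi_{ik\alpha}$ are left $\cA$-linear. Comparing coefficients in
\eqref{multiple} we find
$m\,w_\beta=-\sum_{i,k,\alpha}\varphi_{ik\alpha}(m)\,x_{ik\alpha\beta}$, so
$w_\beta\in J$.

As $y$ and $z$ vary, the elements $w$ span the nonzero subcomodule
$W=b_j(P(I,j))$ of $\Gamma^{n-1}\cong\cA\ox X^{n-1}$. The span $\cA_0$ of
their coefficients $w_\beta$ is the image of the contraction
$W\ox(X^{n-1})^*\to\cA$. This map is colinear for the appropriate dual
comodule, so $\cA_0$ is a nonzero subcomodule. By (a), $\cA_0\,\cA$ is a
two-sided ideal. It is a subcomodule contained in $J$, and simplicity gives
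$1\in J$. Thus $M$ has a finite dual basis and is projective.
\end{proof}

\begin{proof}[Remark]
Up to the exchange of left and right, $\Gamma$ is the bimodule on which the
calculi of \cite{He} are realized. For the trivial braiding and the relation
given by the antisymmetrizer, $\cA_0\,\cA$ is the first nonzero Fitting ideal
of $M$. The use of invariant ideals of this type to prove projectivity is
familiar (cf.~\cite{Sk1}). For finite tensor categories, exactness of simple
algebras is proved by other means in \cite{CST}.
\end{proof}

In the preceding proof the free module served to produce functionals on $M$.
If a nondegenerate pairing supplies them in advance, the same steps can be
carried out without elements.

\begin{theorem}
\label{dual}
Let $\cC$ be an abelian braided monoidal category whose tensor product is
right exact in each variable and whose unit is simple. Let
$e:X\ox Y\to\one$ be a nondegenerate pairing. Suppose that for some $m$ one
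of the spaces $\End(X^m)$ and $\Hom(X^m\ox Y^m,\,\one)$ has dimension less
than $m!$. Then $e$ is a duality.
\end{theorem}

\begin{proof}
\emph{The relation.} Either hypothesis allows us to apply Lemma
\ref{relation} with $\lambda_n(b)=e_n\,(b\ox1)$. We obtain
$b_1,\,\dots,\,b_n\in B_{n-1}(X)$ such that the morphisms
\begin{displaymath}
\beta_i = e_{n-1}\,(b_i\ox1):Z\to\one, \qquad Z=X^{n-1}\ox Y^{n-1},
\end{displaymath}
are not all zero and
\begin{equation}
\label{paired}
\sum_{i=1}^n\,\beta_i\,(1_{X^{n-1}}\ox e\ox1_{Y^{n-1}})\,(s_i\ox1_{Y^n}) = 0.
\end{equation}
The counterparts of the maps $b_i\,\p_i$ are
\begin{displaymath}
t_i = (\beta_i\ox1_X)\,(1_{X^{i-1}}\ox c_{X,\,X^{n-i}\ox Y^{n-1}}):
X^n\ox Y^{n-1}\to X.
\end{displaymath}
We have
$t_i=(\beta_i\ox1_X)\,(1_{X^{n-1}}\ox c_{X,Y^{n-1}})\,(s_i\ox1)$, so
\eqref{slide} with $W=Y^{n-1}$ gives
\begin{displaymath}
e\,(t_i\ox1_Y) =
\beta_i\,(1_{X^{n-1}}\ox e\ox1_{Y^{n-1}})\,(s_i\ox c_{Y,Y^{n-1}}^{-1}).
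\end{displaymath}
The sum over $i$ vanishes by \eqref{paired}. As $e$ is nondegenerate,
\begin{equation}
\label{tsum}
t_1+\cdots+t_n = 0.
\end{equation}

\emph{The multiplier.} Let $j$ be the least index with $\beta_j\neq0$, and
put $\beta=\beta_j$. Then $t_i=0$ for $i<j$. Let
\begin{displaymath}
u = c_{X,X^{j-1}}\ox1_{X^{n-j}\ox Y^{n-1}}:X\ox Z\to X^n\ox Y^{n-1}
\end{displaymath}
carry the first factor to the $j$-th place. By naturality
\begin{displaymath}
t_j\,u = (\beta\ox1_X)\,c_{X,Z} = 1_X\ox\beta.
\end{displaymath}
Now let $i>j$. By Lemma \ref{transpose} we have
$\beta_i=e_{n-1}\,(1\ox b_i')$, and the braiding in the definition of $t_i$
does not involve the first $j$ factors. So \eqref{nest} shows that
$t_i=(e_j\ox1_X)\,(1_{X^j}\ox g_i)$, where
\begin{displaymath}
g_i = (e_{n-1-j}\ox1_{Y^j\ox X})\,(1_{X^{n-1-j}}\ox b_i'\ox1_X)\,
(1_{X^{i-1-j}}\ox c_{X,\,X^{n-i}\ox Y^{n-1}})
\end{displaymath}
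is a morphism $X^{n-j}\ox Y^{n-1}\to Y^j\ox X$. Again by Lemma
\ref{transpose}, there is $h\in B_j(Y)$ with
$e_j\,(c_{X,X^{j-1}}\ox1)=e_j\,(1\ox h)$. Since
$e_j=e\,(1_X\ox e_{j-1}\ox1_Y)$, we get
$t_i\,u=(e\ox1_X)\,(1_X\ox\gamma_i)$ with
\begin{displaymath}
\gamma_i = (e_{j-1}\ox1_{Y\ox X})\,
\bigl(1_{X^{j-1}}\ox(h\ox1_X)\,g_i\bigr):Z\to Y\ox X.
\end{displaymath}
Put $\gamma=-\sum_{i>j}\gamma_i$. Composing \eqref{tsum} with $u$ gives the
first of the equations
\begin{equation}
\label{almost}
(e\ox1_X)\,(1_X\ox\gamma) = 1_X\ox\beta, \qquad
(1_Y\ox e)\,(\gamma\ox1_Y) = \beta\ox1_Y.
\end{equation}
Under $g\mapsto e\,(1_X\ox g)$ the two sides of the second become
$(e\ox e)\,(1_X\ox\gamma\ox1_Y)$ and $e\,(1_X\ox\beta\ox1_Y)$. These agree by
the first equation, so the second follows from nondegeneracy.

\emph{Cancellation.} The morphism
$(1_Y\ox e\ox1_X)\,(\gamma\ox\gamma):Z\ox Z\to Y\ox X$ can be computed with
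either equation of \eqref{almost}. This yields
\begin{displaymath}
\gamma\ox\beta = \beta\ox\gamma.
\end{displaymath}
Since $\one$ is simple and $\beta\neq0$, the morphism $\beta$ is an
epimorphism. By right exactness so are $1_W\ox\beta$ and $\beta\ox1_W$ for
every $W$. Let $\kappa:N\to Z$ be the kernel of $\beta$. Then
\begin{displaymath}
\gamma\,\kappa\,(1_N\ox\beta) = \gamma\,\kappa\ox\beta
= \beta\,\kappa\ox\gamma = 0,
\end{displaymath}
so $\gamma\,\kappa=0$. Hence $\gamma=\eta\,\beta$ for some
$\eta:\one\to Y\ox X$. We insert this in \eqref{almost} and cancel the
epimorphisms $1_X\ox\beta$ and $\beta\ox1_Y$. The result is \eqref{zigzag}.
\end{proof}

\begin{proof}[Remark]
The bound $m!$ is that of \cite{EP}. The gain over that paper is that
$\beta$ need not split; the last step adapts the usual proof that a
surjective map in a Morita context is bijective. Some growth condition is
necessary, as the pairing of an infinite-dimensional vector space with its
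dual shows; there $\lambda_n$ has rank exactly $n!$. Simplicity of the unit
cannot be dropped either: over $\dC[t]/(t^2)$ the simple module pairs
nondegenerately with itself into the socle, but it is not rigid.
\end{proof}

\subsubsection*{Example 1: Hopf subalgebras}

\begin{theorem}
\label{hopf}
Let $\cK$ be a Hopf subalgebra of a coquasitriangular Hopf algebra $\cH$.
Then $\cH$ is projective and has $\cK$ as a direct summand, both as a left
and as a right $\cK$-module. In particular $\cH$ is faithfully flat over
$\cK$ on both sides.
\end{theorem}

\begin{proof}
We work with bicomodules, as in Example 1 of Section \ref{genfacts}. A
nonzero ideal of $\cK$ which is a subbicomodule contains an element $a$ with
$\e(a)=1$. It then contains $a_{(1)}\,S(a_{(2)})=1$, so $\cK$ is simple. By
Theorem \ref{local} the local module $\cH/\cK$ is projective as a left
module, whence $\cH\cong\cK\oplus\cH/\cK$. Both $\cH$ and $\cK$ are
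coquasitriangular, so $S$ is bijective on both and carries the assertion
over to right modules.
\end{proof}

Projectivity cannot be improved to freeness, which fails already for
commutative Hopf algebras (cf.~\cite{Mon} Sect.~3.5). The next statement
extends a theorem of Molnar on commutative Hopf algebras \cite{Mol}. It
answers the question of Wu and Zhang whether noetherian Hopf algebras are
finitely generated (cf.~\cite{WZ}) in the coquasitriangular case.

\begin{corollary}
A left noetherian coquasitriangular Hopf algebra $\cH$ is finitely generated
as an algebra, and so are all its Hopf subalgebras.
\end{corollary}

\begin{proof}
Put $\cK^+=\cK\cap\ker\e$. By faithful flatness, $\cK$ is the algebra of
coinvariants of $\cH\to\cH/\cH\,\cK^+$ (cf.~\cite{Ta2} Thm.~1). So $\cK$ is
determined by the left ideal $\cH\,\cK^+$, and the Hopf subalgebras satisfy
the ascending chain condition. For a finite-dimensional subcoalgebra $C$ we
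have $S^2(C)=C$, so the algebra generated by $C+S(C)$ is a Hopf subalgebra.
Every Hopf subalgebra is a directed union of such algebras, hence equal to
one of them.
\end{proof}

\subsubsection*{Example 2: Vertex operator algebras}

For a module $W$ let $C_1(W)$ be the span of the vectors $a_{-1}w$, where
$w\in W$ and $a\in V$ has positive weight. Put $d(W)=\dim W/C_1(W)$. The
module is called $C_1$-cofinite if $d(W)$ is finite.

\begin{theorem}
\label{voa}
Let $V$ be a simple, self-contragredient vertex operator algebra of CFT type.
\begin{enumerate}
\item If $V$ is $C_2$-cofinite, then every module $W$ is rigid, with dual
$W'$.
\item Without this assumption, let $\cC$ be any category as in Example 2 of
Section \ref{genfacts}. If $W\in\cC$ and both $W$ and $W'$ are
$C_1$-cofinite, then $W$ is rigid, with dual $W'$.
\end{enumerate}
\end{theorem}

\begin{proof}
The unit $V$ is simple and the pairing $e_W$ is nondegenerate. By Theorem
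\ref{dual} it is enough to show that $\dim\Hom(W^m\boxtimes(W')^m,\,V)$ grows
at most exponentially in $m$.

In the first case let $\ell$ denote the length, and let $K$ be the largest
length of a tensor product of two simple modules. Right exactness and
induction give $\ell(W_1\boxtimes W_2)\leq K\,\ell(W_1)\,\ell(W_2)$. Since
$\dim\Hom(Z,V)\leq\ell(Z)$ for every $Z$, the assertion follows.

In the second case we use $d$ in place of $\ell$. A nonzero morphism
$Z\to V$ is surjective, so its composite with the projection onto $V_0$ is
nonzero. This composite vanishes on $C_1(Z)$. Hence
$\dim\Hom(Z,V)\leq d(Z)$, and it remains to apply Nahm's inequality
\begin{displaymath}
d(W_1\boxtimes W_2)\leq d(W_1)\,d(W_2)
\end{displaymath}
(cf.~\cite{Na,Mi}). We recall its proof. Let $\cY$ be the intertwining
operator of the tensor product. By the construction in \cite{HLZ}, an element
$\xi\in(W_1\boxtimes W_2)'$ is determined by the bilinear form
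$F(w_1,w_2)=\langle\xi,\,\cY(w_1,1)\,w_2\rangle$. Suppose that $\xi$ vanishes
on $C_1(W_1\boxtimes W_2)$. For $a$ of positive weight the Jacobi identity
then gives
\begin{eqnarray*}
F(a_{-1}w_1,\,w_2) &=& \sum_{k\geq0}F(w_1,\,a_kw_2), \\
F(w_1,\,a_{-1}w_2) &=& -\sum_{k\geq0}(-1)^k\,F(a_kw_1,\,w_2).
\end{eqnarray*}
The arguments on the right have smaller total weight than those on the left.
By induction $F$ is determined by its restriction to graded complements of
$C_1(W_1)$ and $C_1(W_2)$, which proves the inequality.
\end{proof}

McRae has shown that for $V$ as in the first part of Theorem \ref{voa} the
category of modules is a factorizable finite ribbon category, provided that
it is rigid (cf.~\cite{Mc}). This proviso can now be removed: the modules of
every simple, self-contragredient, $C_2$-cofinite vertex operator algebra of
CFT type form a modular tensor category, not necessarily semisimple.

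\end{document}
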